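\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pr}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bM}{\mathbf M}
\newcommand{\step}[1]{\medskip\emph{Step #1.}}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Cr}{Cr}
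\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The Generalised Cone Conjecture beyond klt surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce the Generalised Cone Conjecture in every dimension from the classical Cone Conjecture for the base of the MRC fibration. On surfaces we prove it with no assumption on the singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{Calabi--Yau generalised pair} $(X,B+M)$ consists of a $\Q$-factorial complex projective variety $X$, an $\R$-divisor $B\geq0$ and a nef $\R$-divisor $M$ with $K_X+B+M\equiv0$. It is klt, or log canonical, if $(X,B)$ is. The Generalised Cone Conjecture of Lazi\'c, Stenger and Xie \cite{LSX1} concerns the cones
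$$\Nef^e(X)=\Nef(X)\cap\Eff(X),\qquad \Mov^e(X)=\overline{\Mov}(X)\cap\Eff(X)$$
of a very general klt pair of this kind. It asserts that each has a rational polyhedral fundamental domain for a group of geometric origin. The main theorem of \cite{LSX1,LSX2} proves this for \emph{klt} pairs of \emph{dimension two}. We address both restrictions:
\begin{enumerate}[\normalfont (i)]
\item in any dimension the conjecture reduces to the classical one for $K$-trivial varieties, and it holds for all uniruled threefolds;
\item the klt assumption can be deleted in dimension two, but it cannot be relaxed to log canonical in dimension three.
\end{enumerate}

\medskip
\noindent{\sc Main results}
\medskip

Let $\Aut^s(X,B)$ be the group of \emph{semilinear} automorphisms of $X$ which preserve each component of $B$. These are automorphisms of the scheme $X$ lying over an automorphism of the field $\C$. Define $\PsAut^s(X,B)$ in the same way with birational maps which are isomorphisms in codimension one. Both groups act on $N^1(X)_\R$ and preserve $[K_X]$, $\Eff(X)$, $\overline{\Mov}(X)$ and the lattice of Weil divisors. The first also preserves $\Nef(X)$ and the intersection form. On a surface it therefore acts through the group $\Cr(X)$ of \emph{Cremona isometries}: the isometries preserving that lattice, $[K_X]$ and $\Eff(X)$.

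The term \emph{very general} is made precise in Definition \ref{dfn:vg}. We consider the following condition on a variety $R$.
\begin{enumerate}
\item[(C)] If $Y$ is a $\Q$-factorial terminal projective variety birational to $R$ with $K_Y\equiv0$, then $\PsAut(Y)$ has a rational polyhedral fundamental domain on $\Mov^e(Y)$.
\end{enumerate}

\begin{thmA}\label{thm:A}
Let $(X,B+M)$ be a very general klt Calabi--Yau generalised pair of any dimension. Assume that the base $R$ of the MRC fibration of $X$ satisfies {\normalfont(C)}. Then:
\begin{enumerate}[\normalfont (a)]
\item $\Aut^s(X,B)$ has a rational polyhedral fundamental domain on $\Nef^e(X)$;
\item $\PsAut^s(X,B)$ has a rational polyhedral fundamental domain on $\Mov^e(X)$.
\end{enumerate}
\end{thmA}

\begin{thmA}\label{thm:B}
The Generalised Cone Conjecture holds if $\dim R\leq2$, and if $R$ is birational to an abelian variety. In particular, it holds for all uniruled threefolds.
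\end{thmA}

Condition (C) is the Morrison--Kawamata conjecture for $R$. We do not prove it, and it is all that separates Theorem \ref{thm:A} from the full conjecture. In dimensions at least five our proof uses the existence of minimal models from the recent preprint \cite{OAI}; it enters only in Lemma \ref{lem:geo}.

In the next theorem $B$ may have arbitrary coefficients. Thus $X$ can be any $\Q$-factorial surface with ${-}K_X$ pseudoeffective.

\begin{thmA}\label{thm:C}
Let $(X,B+M)$ be a Calabi--Yau generalised pair of dimension $2$ with arbitrary singularities. Let $S\to X$ be the minimal resolution, and let $\Sigma$ consist of the exceptional curves and the strict transforms of the components of $B$. Assume that $(S,\Sigma)$ is very general, or that every $(-2)$-curve on $S$ belongs to $\Sigma$. Then $\Cr(X)$ has a rational polyhedral fundamental domain on $\Nef^e(X)$.
\end{thmA}

\begin{thmA}\label{thm:D}
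There is a very general log smooth, log canonical threefold pair $(X,B)$ with $K_X+B\sim0$ such that no group preserving either the lattice $N^1(X)$ or the intersection form acts on $\Nef^e(X)=\Mov^e(X)$ with a rational polyhedral fundamental domain.
\end{thmA}

\medskip
\noindent{\sc Related results}
\medskip

The closest predecessor of Theorem \ref{thm:A} is the theorem of Xu \cite{Xu}, who deduces the classical Cone Conjecture for rationally connected klt Calabi--Yau pairs (so $M=0$) from the existence of good minimal models. He too combines Mori fibre spaces with Birkar's boundedness theorems. For $M\not\equiv0$, the movable cone of $\pr^3$ blown up at eight very general points is treated in \cite{SX}. Some genericity assumption is necessary by \cite{LSX3}.

Theorem \ref{thm:C} was known for $\pr^2$ blown up at nine very general points \cite{DU}, for generic Sakai surfaces \cite{LSX2} and for generic Looijenga pairs \cite{Li}. Our proof uses neither root systems nor a Torelli theorem. The example in Theorem \ref{thm:D} is a variant of a construction of Cutkosky \cite{Cut}.

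\medskip
\noindent{\sc Outline of the paper}
\medskip

In Section \ref{sec:gen} we write a generic ample class as a positive combination of divisors of bounded degree on a bounded model. The induction is modelled on \cite{Bir23}. In Section \ref{sec:fin} we show that a very general pair has finitely many such models up to automorphisms of $\C$. This gives Theorem \ref{thm:A} for the cones spanned by rational classes (Section \ref{sec:rat}). To identify these with the effective cones we need nef anticanonical classes to be effective. That is known up to dimension three \cite{LMPTX}, and Section \ref{sec:eff} supplies the argument in general. Its idea of comparing jets on a $\pr^1$-bundle over $X\times X$ with jets along the diagonal comes from the proof of canonical nonvanishing in \cite{OAI}; see also the account with Wronskians in \cite{Jet}.

\section{Preliminaries}

Varieties are normal, projective and complex unless stated otherwise. An \emph{SQM} is a small $\Q$-factorial modification. The \emph{$H$-degree} of a divisor $D$ on $X$ is $D\cdot H^{\dim X-1}$. A divisor is \emph{num-effective} if its class lies in $\Eff(X)$.

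\subsection{Actions on cones}

For a closed convex cone $\mathcal C$, let $\mathcal C^+$ be the convex hull of its rational points.

\begin{thm}[\cite{Loo}]\label{thm:loo}
Let $\mathcal C$ be a closed strictly convex cone with non-empty interior, and let $G$ be a linear group preserving $\mathcal C$ and a lattice. Let $\Pi\subseteq\mathcal C$ be a rational polyhedral cone such that $G\cdot\Pi$ is dense in $\mathcal C$. Then:
\begin{enumerate}[\normalfont (a)]
\item $G\cdot\Pi=\mathcal C^+$, and $G$ has a rational polyhedral fundamental domain on $\mathcal C^+$;
\item each face of $\mathcal C^+$ is cut out by a rational linear form which is non-negative on $\mathcal C$.
\end{enumerate}
\end{thm}

\begin{proof}
By the Siegel property \cite[Theorem 3.8]{Loo}, the translates of $\Pi$ have finitely many distinct intersections with any rational polyhedral subcone of $\mathcal C$. Hence $G\cdot\Pi$ contains the interior of $\mathcal C$. Now (a) is \cite[Proposition 4.1 and Application 4.14]{Loo}, and (b) is the duality $F^{\dagger\dagger}=F$ of \cite[Section 5]{Loo}.
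\end{proof}

\subsection{Very general pairs}

A \emph{marked variety} $(Y,\Sigma)$ is a $\Q$-factorial terminal variety with a finite list of prime divisors. Let $\tau(Y,\Sigma)$ be the least transcendence degree over $\Q$ of an algebraically closed subfield of $\C$ over which it is defined.

A \emph{deformation} of $(Y,\Sigma)$ is a flat projective morphism $\cY\to T$ from a $\Q$-factorial variety to a smooth pointed curve, with central fibre $Y$ and with prime divisors restricting to the members of $\Sigma$. We require that $N^1(\cY/T)_\Q\to N^1(Y)_\Q$ is surjective and that a very general fibre $(Y_t,\Sigma_t)$ is a marked variety.

\begin{dfn}\label{dfn:vg}
A marked variety $(Y,\Sigma)$ is \emph{very general} if $\tau(Y_t,\Sigma_t)\leq\tau(Y,\Sigma)$ for a very general fibre of every deformation. A klt pair $(X,B+M)$ is \emph{very general} if this holds for a $\Q$-factorial terminalisation $Y$ of $(X,B)$, marked by the exceptional divisors and the components of $B$.
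\end{dfn}

This covers the usual meaning. Indeed, let $(Y,\Sigma)$ be a very general fibre of an algebraic family which induces all its small deformations. Then a very general fibre of any deformation is conjugate to $(Y,\Sigma)$ under $\Aut(\C)$, so it has the same $\tau$.

\begin{lem}\label{lem:exists}
Every marked variety can be made very general by passing finitely many times to a very general fibre of a deformation.
\end{lem}

\begin{proof}
Let $A$ be very ample on $Y$ without higher cohomology, and restrict a deformation to a small disc. A multiple of $c_1(A)\in H^2(Y,\Z)=H^2(\cY,\Z)$ comes from a line bundle on $\cY$, so $c_1(A)$ vanishes in $H^2(\cY,\OO_\cY)$. As $Y$ has rational singularities, $H^1(\cY,\OO_\cY)\to H^1(Y,\OO_Y)$ is onto. Hence $A$ extends, and it keeps its properties on nearby fibres. All successive deformations thus lie in one bounded family, on which $\tau$ is bounded.
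\end{proof}

We will \emph{spread out} bounded sequences of polarised varieties with divisors. After passing to a subsequence, they are the fibres of a family over a smooth $\overline\Q$-variety $T$ at points $t_i\in T(\C)$, where each proper closed subset of $T$ contains only finitely many $t_i$. We may shrink $T$ and replace it by finite covers. If the varieties are $\Q$-factorial and $\varepsilon$-lc for a fixed $\varepsilon>0$, then the geometric generic fibre is $\Q$-factorial and klt; see \cite[Proposition 2.9]{FM} and its proof.

\begin{lem}\label{lem:conj}
Let $(Y_i,\Sigma_i,H_i)$ be spread out as above, and let $t\in T(\C)$ lie over the generic point. Assume that $\tau(Y_t,\Sigma_t)\leq\tau(Y_i,\Sigma_i)$ for all $i$. Then for $i,j\gg0$ there is a semilinear isomorphism $(Y_i,\Sigma_i)\to(Y_j,\Sigma_j)$ sending $[H_i]$ to $[H_j]$.
\end{lem}

\begin{proof}
N\'eron--Severi groups do not change under extensions of algebraically closed fields. So $(Y_t,\Sigma_t,[H_t])$ is a geometric generic fibre of a family over a $\overline\Q$-variety $S$ of dimension $\tau(Y_t,\Sigma_t)$. The two families become isomorphic, with numerically equivalent polarisations, over a $\overline\Q$-variety dominating $T$ and $S$. For $i\gg0$ the triple $(Y_i,\Sigma_i,[H_i])$ is therefore the fibre at a point $s_i\in S(\C)$. As $\tau(Y_i,\Sigma_i)\geq\dim S$, the point $s_i$ lies over the generic point of $S$. Any two such points differ by an automorphism of $\C$.
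\end{proof}

\subsection{Calabi--Yau structures}

We first dispose of real coefficients.

\begin{lem}\label{lem:rational}
Let $(X,B)$ be a $\Q$-factorial klt pair with ${-}(K_X+B)$ nef. Then there is a $\Q$-divisor $B'$ with the same properties, support and terminalisations.
\end{lem}

\begin{proof}
Let $V$ be the span of the components of $B$, and let $V_0\subseteq V$ be the smallest rational affine subspace containing $B$. Choose a ball $U\subseteq V$ about $0$ such that $(X,B+D)$ is klt for $D\in U$. Suppose that ${-}(K_X+B-D)$ is negative on an extremal ray, where $D\in U$. The ray is then $(K_X+B+D)$-negative; let $\Gamma$ be a curve of least degree in it. By the bound on lengths of extremal rays, $(K_X+B+D')\cdot\Gamma\geq-2\dim X$ for all $D'\in U$. Since $(K_X+B)\cdot\Gamma\leq0$, this bounds the intersection numbers of $\Gamma$ with $K_X$ and with the components of $B$.

So near $B$, nefness of ${-}(K_X+B')$ is expressed by finitely many rational affine inequalities. Each is strict at $B$ or is an equality on $V_0$. Discrepancies are also rational affine functions. Hence any rational $B'\in V_0$ close to $B$ will do.
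\end{proof}

A \emph{CY structure of index $q$} on a $\Q$-factorial variety $X$ is a b-divisor $\bB$ with coefficients in $\frac1q\Z\cap(-\infty,1)$ whose trace $B$ on $X$ is effective, such that $\bM=-(\mathbf K+\bB)$ descends to a nef divisor on some resolution. We write $M$ for the trace of $\bM$. This is a generalised klt pair in the sense of \cite{BZ}, with log discrepancies $a(E)=1-\operatorname{mult}_E\bB\geq1/q$. The pair $(X,B')$ of Lemma \ref{lem:rational} defines such a structure.

Call a prime divisor $E$ over $X$ \emph{low} if $a(E)\leq1$. Only finitely many low divisors are exceptional, and any set of them can be extracted on a $\Q$-factorial model \cite[Section 4]{BZ}. Extracting all of them gives a \emph{terminal model}. These models, and all $\Q$-factorial birational contractions of $X$, inherit the structure.

If $D-K_X$ is big and $0<\theta\ll1$, then perturbing $(1-\theta)(B+M)+\theta(D-K_X)$ on a resolution gives
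\begin{equation}\label{eq:klt}
K_X+\Delta\sim_\R\theta D\quad\text{with $(X,\Delta)$ klt and $\Delta$ big.}
\end{equation}
Thus \cite{BCHM} applies to such $D$, and in particular to all big divisors.

\begin{lem}\label{lem:adj}
Let $f\colon X\to Z$ be a Mori fibre space, where $X$ has a CY structure of index $q$. Then $Z$ has a CY structure whose index depends only on $q$ and $\dim X$. The valuation of a low divisor over $X$ restricts on $\C(Z)$ to zero or to a multiple of the valuation of a low divisor.
\end{lem}

\begin{proof}
For a prime divisor $P$ on a resolution $Z'$ of $Z$, set $a(P)=\min a(E)/\operatorname{mult}_Ef^*P$, where $E$ runs over the divisors over $X$ dominating $P$. This defines a CY structure by the generalised canonical bundle formula \cite[Theorem 1.4]{Fil}, and the last assertion is clear. We bound the denominator of $t=a(P)$ as in \cite[Proposition 6.3]{Bir19} and \cite[Theorem 1.5]{FM}.

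Shrink $Z'$ around the generic point of $P$. Let $W\to Z'$ be a log resolution on which $\bM$ descends, and put $\Gamma=\bB_W+tf^*P$. For $0<\eta\ll1$, let $\Theta$ be obtained from $\Gamma$ by giving the coefficient $1-\eta$ to the components of $f^*P$ and to the horizontal divisors exceptional over $X$. Then
$$K_W+\Theta+\bM_W\sim_{\Q,Z'}F:=\Theta-\Gamma+sf^*P,$$
where $s$ is least with $F\geq0$. The support of $F$ omits some component of $f^*P$, and every omitted component has coefficient $1$ in $\Gamma$. The horizontal components of $F$ are exactly the horizontal divisors exceptional over $X$. An MMP with scaling over $Z'$ therefore contracts precisely $F$: first its horizontal part, and then the rest, which is very exceptional \cite{Bir12}. The resulting variety $W'$ has ${-}K_{W'}$ big over $Z'$, so it is of Fano type over $Z'$. Moreover, $q\Gamma_{W'}$ is integral.

By boundedness of relative complements \cite[Theorem 1.2]{FM}, there are a bounded $N$ and $\Gamma^+\geq\Gamma_{W'}$ such that, over a general point of $P$, the generalised pair $(W',\Gamma^++\bM)$ is log canonical and $N(K_{W'}+\Gamma^++\bM_{W'})\sim0$. Over the generic point of $P$, the divisor $\Gamma^+-\Gamma_{W'}$ is a multiple of the fibre, so it vanishes by log canonicity. Hence $Ntf^*P\sim0$ there, which gives $Nt\in\Z$.
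\end{proof}

We will use the following remark. If $A$ is very ample and $D$ is pseudoeffective of $A$-degree $e$, then
\begin{equation}\label{eq:deg}
eA-D\ \text{is pseudoeffective.}
\end{equation}
For prime $D$ this follows from a general finite projection, and the general case follows by taking sums and limits.

\begin{lem}\label{lem:bdd}
Let $X$ have dimension $n$ and a CY structure of index $q$. Let $f\colon X\to Z$ be a contraction with ${-}K_X$ big over $Z$, and let $A$ be very ample on $Z$ with $A^{\dim Z}\leq r$. Then $X$ has a very ample divisor $H$ such that $H^n$ and the $H$-degrees of the following are bounded in terms of $n,q,r$:
\begin{enumerate}[\normalfont (a)]
\item $qM$ and the components of $B$;
\item $f^*D$, for every pseudoeffective $\Q$-Cartier $D$ of $A$-degree at most $r$;
\item the $f$-exceptional prime divisors, if $f$ is birational.
\end{enumerate}
\end{lem}

\begin{proof}
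Take a general $\Gamma\in|f^*A|$. Birkar's boundedness of generalised Fano type fibrations \cite[Theorem 2.3]{Bir24}, applied to $(X,B+\frac12\Gamma+\bM)\to Z$, says that $(X,\Gamma)$ is log bounded. This bounds $H^n$ and the degrees of $f^*A$ and ${-}K_X=B+M$. That gives (a), and (b) follows from \eqref{eq:deg}. The divisors in (c) lie in the ramification divisor of a general projection $X\to Z\to\pr^n$, whose class is $K_X+(n+1)f^*A$.
\end{proof}

A divisor is \emph{basic} if it is prime or is the pushforward of a nef Cartier divisor from a resolution. For example, $qM$ is basic.

\begin{lem}\label{lem:geo}
Let $X$ have a CY structure, and let $\Pi\subseteq N^1(X)_\R$ be a cone spanned by finitely many basic divisors. Then $\Pi\cap\overline{\Mov}(X)$ is a finite union of rational polyhedral cones $\Pi\cap\Nef(X_j)$, where the $X_j$ are SQMs of $X$. Moreover, $\Mov^e(X)\subseteq\overline{\Mov}(X)^+$ and $\Nef^e(X)\subseteq\Nef(X)^+$.
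\end{lem}

\begin{proof}
Let $\mathcal P$ be the convex hull of the generators. For a small $\eta>0$ and all $D\in\mathcal P$, the divisor $\eta D=K_X+B+M+\eta D$ is the adjoint divisor of an NQC generalised klt pair. The same holds on any $\Q$-factorial birational contraction. So on each such model the nef elements of $\mathcal P$ form a rational polytope \cite[Proposition 3.20]{HL}. Every $D\in\mathcal P$ also has a terminating MMP. Indeed, by \cite{TX} and \cite[Theorem 4.1]{HL} this follows from the existence of minimal models for smooth varieties, which is classical up to dimension four and follows from \cite{OAI} in general.

We claim that finitely many MMPs serve all elements of any polytope $\mathcal Q\subseteq\mathcal P$, and we argue by induction on $\dim\mathcal Q$. By compactness we may work near a point $D_0$. The steps of a $D_0$-MMP are negative for all nearby divisors, so we may assume that $D_0$ is nef. Write $D_0=\sum r_iN_i$ with $r_i>0$ and $N_i$ nef Cartier. After shrinking $\mathcal Q$, each $D\in\mathcal Q$ is proportional to some $\eta D'+kD_0$ with $D'\in\mathcal P$ and $kr_i>2\dim X$ for all $i$. By the bound on lengths of extremal rays, every $D$-MMP is $D_0$-trivial. If $D\neq D_0$ lies between $D_0$ and a point $D''$ of a proper face, a $D''$-MMP is therefore a $D$-MMP. The claim follows.

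An MMP for a class in $\overline{\Mov}(X)$ consists of flips, which gives the first statement. For the second, let $\Pi$ be spanned by the components of an effective divisor.
\end{proof}

\section{Generators of bounded degree}\label{sec:gen}

In this section no genericity of the pair is needed. We keep track of effectivity by means of the following statement, which is proved in Section \ref{sec:AB}.
\begin{enumerate}
\item[$(\mathrm N_d)$] If $(X,B)$ is a klt pair of dimension at most $d$, $B$ is a $\Q$-divisor and ${-}(K_X+B)$ is nef, then ${-}(K_X+B)$ is num-effective.
\end{enumerate}
A basic divisor is \emph{good} if it is prime, or if it comes from a nef Cartier b-divisor whose trace on a terminal model is num-effective. The latter means that the coefficients along all low divisors become non-negative after adding a numerically trivial $\Q$-divisor. By Lemma \ref{lem:adj} this property is preserved under pullback along a Mori fibre space. Good divisors are num-effective. If $(\mathrm N_{\dim X})$ holds then $qM$ is good, since by Lemma \ref{lem:geo} the trace of $\bM$ is nef on some terminal model.

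A class in $N^1(X)_\R$ is \emph{generic} if it lies on no rational hyperplane.

\begin{thm}\label{thm:gen}
Fix $n$, $q$ and a variety $R$ satisfying {\normalfont(C)}. There is a constant $c$ with the following property. Let $X$ have dimension $n$, a CY structure of index $q$, and MRC base birational to $R$. Let $L$ be a generic ample class. Then some SQM $X'$ of $X$ has a very ample divisor $H$ with $H^n\leq c$, such that $L$ is a non-negative combination of basic divisors of $H$-degree at most $c$.

If $(\mathrm N_{n-1})$ holds, each of these divisors can be taken to be good or equal to $qM$.
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.

\step1 Assume that $K_X\not\equiv0$, so that $K_X$ is not pseudoeffective. The $K_X$-MMP with scaling of $L$ gives $\psi\colon X\dashrightarrow X_1$, a Mori fibre space $f\colon X_1\to Z$ and $s>0$ with $K_{X_1}+s\psi_*L\equiv f^*L_Z$, where $L_Z$ is semiample. Thus
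\begin{equation}\label{eq:dec}
sL\equiv B+M+\psi^*f^*L_Z+E,
\end{equation}
with $E\geq0$ exceptional for $\psi$. A rational curve class on $Z$ lifts to a rational $K_{X_1}$-trivial class on $X_1$. Since $\psi_*L$ is generic, so is $L_Z$. In particular, $L_Z$ is ample.

By Lemma \ref{lem:adj} and induction, $L_Z\equiv\sum a_iD_i$ with $a_i\geq0$, where the $D_i$ are basic of bounded degree on a bounded SQM $(Z',A)$ of $Z$. Under $(\mathrm N_{n-1})$ they are all good. Let $A_Z$ be the transform of $A$ on $Z$. No divisor on $X_1$ has image of codimension at least two, so $f^*A_Z$ is movable. Also, $kf^*A_Z-K_{X_1}$ is big for $k\gg0$. By \eqref{eq:klt}, $f^*A_Z$ is semiample on an SQM $X_1'$ of $X_1$. We obtain a contraction $X_1'\to Z'$ with ${-}K_{X_1'}$ big over $Z'$.

The $\psi$-exceptional divisors are low, and extracting them gives an SQM $X'\to X_1'$ of $X$. Apply Lemma \ref{lem:bdd} to $X_1'\to Z'$ and then to $X'\to X_1'$. We find that $X'$ is bounded, and that $qM$, the components of $B$, the $\psi$-exceptional divisors and the pullbacks of the $D_i$ from $Z'$ have bounded degree.

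If $D_i$ is prime, let $D_i'$ be the strict transform of $f^*D_i$ on $X$. Otherwise pull back the corresponding nef b-divisor, and let $D_i'$ be its trace on $X$. By the Negativity lemma, $\psi^*f^*D_i-D_i'$ is effective and $\psi$-exceptional, and on $X'$ the divisor $D_i'$ is at most the pullback of $D_i$ from $Z'$. Substituting into \eqref{eq:dec} gives the result.

\step2 Assume that $K_X\equiv0$ and that $X$ is not canonical. Then $B=0$ and $\bM\equiv0$. Let $g\colon W\to X$ extract one divisor $E$ with $b=1-a(E)>0$, so that $K_W+bE\equiv0$. Apply Step 1 to a generic ample class $g^*L-\eta E$. We obtain a bounded SQM $(W',H')$ of $W$, on which $E$ has bounded degree as $b\geq1/q$. We push the resulting decomposition forward to $X$. By \eqref{eq:deg}, it remains to find a bounded SQM of $X$ on which the transform of $H'$ has bounded degree.

It suffices to do this along a subsequence of any given sequence of triples $(W',E,H')$, so we spread out. On the geometric generic fibre, $bE$ is a klt Calabi--Yau boundary. There $\kappa_\sigma(E)=0$ by semicontinuity, so $N_\sigma(E)=E$ by \cite[V.1.12]{Nak}. Hence for small rational $t>0$, a minimal model of $E+tH'$ contracts exactly $E$. This contraction extends over an open subset of the base. We obtain bounded varieties, isomorphic to the given $X$ in codimension one, on which the transform of $H'$ is $\Q$-Cartier of bounded degree. Now apply Lemma \ref{lem:bdd} to their small $\Q$-factorialisations.

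\step3 Assume that $K_X\equiv0$ and that $X$ is canonical. Then $X$ is not uniruled, so it is birational to $R$. Fix $Y$ as in (C) and a fundamental domain $\Pi$. There is a birational contraction $Y\dashrightarrow X$. After composing with a pseudo-automorphism of $Y$, the pullback of $L$ lies in $\Pi$.

The cone $\Pi$ lies in a cone spanned by finitely many prime divisors. By Lemma \ref{lem:geo} it is covered by finitely many polyhedral cones, each nef on an SQM of $Y$. The ample model of a big class in such a cone depends only on the smallest face containing it. So only finitely many contractions $Y\dashrightarrow X$ occur, and we use the images of those prime divisors.
\end{proof}

\section{Finiteness of bounded models}\label{sec:fin}

Throughout this section $(Y,\Sigma)$ is a marked variety of dimension $n$. It has a CY structure with no exceptional low divisors, and $\Sigma$ contains the components of $B$. Our aim is the following theorem.

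\begin{thm}\label{thm:fin}
Assume that $(Y,\Sigma)$ is very general, and fix $c$. Consider very ample divisors $H$ on SQMs of $Y$ with $H^n\leq c$, such that the members of $\Sigma$ and some basic divisors spanning $N^1(Y)_\R$ have $H$-degree at most $c$. Then the classes $[H]\in N^1(Y)_\R$ form finitely many orbits under $\PsAut^s(Y,\Sigma)$.
\end{thm}

We need to turn a deformation of an SQM into a deformation of $Y$. The method is that of \cite{dFH,HMX}; compare \cite[Lemma 2.12]{Xu}.

\begin{lem}\label{lem:flop}
Let $\cY\to T$ be a deformation of an SQM $(Y',\Sigma)$ of $(Y,\Sigma)$. Assume that there are a resolution $p\colon\cW\to\cY$ and a $\Q$-divisor $\mathcal B$ with $p_*\mathcal B\geq0$, such that $(\cW,\mathcal B)$ is log smooth over $T$. Assume further that $\bM$ descends to the central fibre $W$ and that $\mathcal B|_W=\bB_W$. Then, after shrinking $T$, some SQM of $\cY$ over $T$ is a deformation of $(Y,\Sigma)$.
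\end{lem}

\begin{proof}
Let $\mathcal U\subseteq N^1(\cY/T)_\R$ be the open convex set of classes restricting to the interior of $\overline{\Mov}(Y')$.

\step1 Let $D\in\mathcal U$ be a $\Q$-divisor which is big over $T$. Write $p^*D\sim_{\Q,T}A+F$ with $A$ ample and $F\geq0$ not containing $W$. For $0<\eta\ll1$, the divisor $\eta A-K_\cW-\mathcal B$ is ample on $W$, hence over a neighbourhood of the central point. Let $\Gamma$ be a general effective $\Q$-divisor in its class with small coefficients, and put $\Delta=p_*(\mathcal B+\Gamma+\eta F)$. Then $K_\cY+\Delta\sim_{\Q,T}\eta D$. The pair $(Y',\Delta|_{Y'})$ is terminal, and $(\cY,\Delta+Y')$ is plt after shrinking $T$.

Run a $(K_\cY+\Delta)$-MMP over $T$ with scaling. We claim that each step is a flip which is an isomorphism at the codimension one points of both central fibres. Indeed, the contracted curves in the central fibre lie in the stable base locus of the restriction of $D$, which has codimension at least two. So no divisor is contracted. The new central fibre is normal, as the pair stays plt, and the log discrepancies of the restricted pair do not decrease. Its prime divisors have log discrepancy at most $1$. By terminality none of them is exceptional over the old fibre, so none lies in the flipped locus.

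At the end $D$ is nef over $T$. Since intersection numbers are constant in families, the volume of $D$ on the generic fibre equals $\vol(D|_{Y'})$.

\step2 Both volumes are continuous, and $\vol(D|_{Y'})>0$ on $\mathcal U$. So the classes big over $T$ form a non-empty open and closed subset of $\mathcal U$, and all of $\mathcal U$ is big. Apply Step 1 to a $D$ whose restriction is ample on $Y$. The final central fibre has a small morphism to the $\Q$-factorial variety $Y$, so it equals $Y$. A very general fibre is terminal by \cite[Proposition 3.5]{dFH}. It is $\Q$-factorial, because modulo algebraic equivalence its divisor classes are spanned over $\Q$ by restrictions from the total space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fin}]
Suppose that $(Y_i,H_i)$ is an infinite sequence in distinct orbits.

\step1 Apply Birkar's descent theorem \cite[Theorem 1.2]{Bir21} to the generalised pairs on $Y_i$ with boundary $B$ and nef part $\bM+H_i$, whose volumes are at most $c$. It gives bounded smooth models $W_i$ on which $\bM$ and $H_i$ descend with bounded degree. Thus the $W_i\to Y_i$ form a bounded family of morphisms.

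If $D$ is a nef Cartier divisor on a resolution of $Y_i$, then $K+D+jH_i$ has a section for some $1\leq j\leq n+1$, by Kawamata--Viehweg vanishing. This includes $D=0$. Hence $N^1(Y_i)_\R$ is spanned by prime divisors of bounded degree.

Spread out the morphisms together with $H_i$, $\Sigma$ and these prime divisors. After a further resolution we obtain $\cW\to\cY\to T$, where $\cW$ with the marked and exceptional divisors is log smooth over $T$. The coefficients of $\bB_{W_i}$ lie in $\frac1q\Z$ and are less than $1$. They are bounded below in terms of the discrepancies of $Y_i$, which are constant. So we may assume that the $\bB_{W_i}$ are the restrictions of a single divisor $\mathcal B$. As the geometric generic fibre of $\cY$ is $\Q$-factorial and klt, we may also assume that all fibres are klt, and that the N\'eron--Severi group of the geometric generic fibre of $\cW$ is generated by divisors on $\cW$ with $\Q$-Cartier pushforwards.

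\step2 Restrict the family to a smooth complex curve through one of the points $t_i$ and through a point lying over the generic point of $T$. By the last condition, every divisor on the restriction of $\cW$ is numerically equivalent over $\cY$ to an exceptional $\Q$-divisor. Since the singularities are rational, the restriction of $\cY$ is $\Q$-factorial \cite[12.1.4]{KM}. It is therefore a deformation of $(Y_i,\Sigma)$, and Lemma \ref{lem:flop} applies.

The number $\tau$ is unchanged by an SQM, which is the ample model of a numerical class. As $(Y,\Sigma)$ is very general, for $t$ over the generic point we get
$$\tau(Y_t,\Sigma_t)\leq\tau(Y,\Sigma)=\tau(Y_j,\Sigma)\quad\text{for all }j.$$
By Lemma \ref{lem:conj}, two of the classes $[H_j]$ lie in the same orbit. This is a contradiction.
\end{proof}

\section{The rational cones}\label{sec:rat}

Here we combine the two previous sections.

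\begin{thm}\label{thm:rat}
In the setting of Theorem \ref{thm:A}, assume that $B$ is a $\Q$-divisor, and put $G=\PsAut^s(X,B)$.
\begin{enumerate}[\normalfont (a)]
\item $G$ has a rational polyhedral fundamental domain on $\overline{\Mov}(X)^+$.
\item $\Aut^s(X,B)$ has a rational polyhedral fundamental domain on $\Nef(X)^+$.
\item If $(\mathrm N_{\dim X-1})$ holds, then $\overline{\Eff}(X)^+=\Eff(X)+\R_{\geq0}[M]$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(Y,\Sigma)$ be as in Definition \ref{dfn:vg}, and let $L$ be a generic class in the interior of $\overline{\Mov}(X)$. It is ample on an SQM, so Theorem \ref{thm:gen} gives a bounded SQM $X'$ and basic divisors $D_i$. These span $N^1(X)_\R$, as $L$ is generic. Apply Lemma \ref{lem:bdd} to a terminal model $Y'\to X'$, which is an SQM of $Y$. The $D_i$ lift to basic divisors on $Y'$ which are at most their pullbacks. These lifts and the exceptional divisors span $N^1(Y)_\R$. So the polarisation of $Y'$ is as in Theorem \ref{thm:fin}, with $c$ independent of $L$.

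For a fixed polarisation there are only finitely many classes of pseudoeffective Weil divisors of bounded degree. Elements of $\PsAut^s(Y,\Sigma)$ induce elements of $G$. Hence, as $L$ varies, the classes $[D_i]$ lie in finitely many $G$-orbits. Let $\Pi$ be spanned by representatives. Then $G\cdot\Pi$ contains a dense subset of $\overline{\Mov}(X)$. By Lemma \ref{lem:geo}, the cone $\Pi\cap\overline{\Mov}(X)=\bigcup\Pi_j$ is rational polyhedral, where $\Pi_j=\Pi\cap\Nef(X_j)$. Theorem \ref{thm:loo} gives (a), and $\overline{\Mov}(X)^+=G\cdot\bigcup\Pi_j$.

Suppose that $g(\Pi_j)$ contains an ample class of $X$. Then $g$ induces a small morphism $X_j\to X$, which is an isomorphism by $\Q$-factoriality. Choose one such $g_j$ for each $j$ for which one exists. Any other such $g$ has $gg_j^{-1}\in\Aut^s(X,B)$. So the translates of $\sum g_j(\Pi_j)$ under this group cover the ample cone, and (b) follows.

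For (c), let $P+N$ be the divisorial Zariski decomposition of a big class. As $P\in\Mov^e(X)$, we may assume after translation that $P\in\Pi_j$. Since $\vol(P+N)=\vol(P)$, the morphism defined by $P$ on $X_j$ contracts $N$. This morphism depends only on a face of $\Pi_j$. So after adding finitely many prime divisors to $\Pi$, the set $G\cdot\Pi$ contains the big cone. It then equals $\overline{\Eff}(X)^+$ by Theorem \ref{thm:loo}. By Theorem \ref{thm:gen}, each generator of $\Pi$ is num-effective or is a multiple of the $G$-invariant class $[M]$.
\end{proof}

\section{Effectivity of exposed rays}\label{sec:eff}

This section is devoted to the following theorem. It is needed only in dimensions at least four.

\begin{thm}\label{thm:eff}
Let $(X,B)$ be a $\Q$-factorial klt pair with $B$ a $\Q$-divisor and ${-}(K_X+B)$ nef, such that every finite quasi-\'etale cover of $X$ is rationally connected. Let $L$ be a nef Cartier divisor. Assume that $\gamma\in N_1(X)_\Q$ is non-negative on $\overline{\Eff}(X)$ and that $\overline{\Eff}(X)^+\cap\gamma^\perp=\R_{\geq0}[L]$. Then $L$ is num-effective.
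\end{thm}

\subsection{Jets and fibrations}

Let $\xi$ be an ample $\Q$-divisor on a projective variety $Z$ of dimension $N$, not necessarily normal. Write $\deg W=\xi^{\dim W}\cdot W$ for a subvariety $W$. Let $z$ be a very general point, and let $E$ be the exceptional divisor of its blowup. The \emph{width} $\lambda(Z)$ is the supremum of $\ord_z(s)/k$ over non-zero sections $s$ of $k\xi$. Put
$$r_Z(u)=\xi^N-\vol(\xi-uE).$$
Thus the jets of order less than $ku$ at $z$ of sections of $k\xi$ span a space of dimension $r_Z(u)k^N/N!+o(k^N)$. We suppress roundings. Let $\Bs_t(z)$ be the common zero locus of the sections of all $k\xi$ which have order at least $kt$ at $z$.

In the next lemma, $\lesssim$ denotes an inequality up to a factor depending only on $N$. The lemma is in the spirit of \cite{EKL,Nkm,AI}.

\begin{lem}\label{lem:jets}
Let $u>0$.
\begin{enumerate}[\normalfont (a)]
\item For every subvariety $W\ni z$ we have $r_Z(u)\lesssim u^{\codim W}\deg W$.
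\item For some $t\in\{u/2,\dots,u/2^{N+1}\}$, the set $\Bs_t(z)$ has a unique component $V$ through $z$, these components are the fibres of a rational map, and $u^{\codim V}\deg V\lesssim r_Z(u)$. If $u<\lambda(Z)$, then $V\neq Z$.
\item We have $r_Z(u)\leq N\xi^Nu/\lambda(Z)$, and $r_Z(u)=\xi^N$ for $u\geq\lambda(Z)$.
\end{enumerate}
In particular, $r_Z(2u)\lesssim r_Z(u)$.
\end{lem}

We call the map in (b) a \emph{fibration at scale $u$}.

\begin{proof}
Part (c) follows from the concavity of $\vol^{1/N}$. In (a), the variety $W$ moves in a covering family. Cutting down its base, we realise a deformation of $W$ as a general fibre of a morphism from a smooth generically finite cover of $Z$. That fibre has trivial normal bundle, and (a) follows by counting sections on its infinitesimal neighbourhoods.

For (b) we use the differentiation lemma \cite[Proposition 2.3]{EKL}, in the form used in \cite{Nkm,AI}. It says that a section of $k\xi$ of order at least $2kt$ at $z$ has order at least $kt$ along each component $V\ni z$ of $\Bs_t(z)$. Hence $\Bs_t(z')\subseteq\Bs_{2t}(z)$ for very general $z'\in V$. Choose $t$ in the given set with $\dim_z\Bs_t(z)=\dim_z\Bs_{2t}(z)$, and choose $V$ of this dimension. Then $V$ is a component of $\Bs_{2t}(z)$. The point $z'$ is very general in $Z$, so comparing dimensions gives $\Bs_t(z')=V$ near $z'$. This shows uniqueness, and that $z\mapsto[V]$ is the required rational map.

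Let $c=\codim V$. For sufficiently divisible $k$, let $P$ be the free part, on a resolution, of the system of sections of $k\xi$ of order at least $2kt$ at $z$. The intersection of $c$ general members has $V$ as a proper component, of multiplicity at least $(kt)^c$. B\'ezout's inequality gives
$$(kt)^c\deg V+P^c\cdot\xi^{N-c}\leq k^c\xi^N.$$
As $P^N\leq P^c\cdot(k\xi)^{N-c}$, letting $k\to\infty$ yields $t^c\deg V\leq r_Z(2t)\leq r_Z(u)$. This is also clear when $c=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eff}}

Assume that $L$ is not num-effective. Then $L\not\equiv0$, the dimension $n$ of $X$ is at least $2$, and $\gamma$ is positive on every prime divisor. Scale $\gamma$ so that it is integral on Weil divisors. We work with sheaves on $X_{\mathrm{reg}}$, and write $\Omega$ for the cotangent sheaf.

We use slopes with respect to movable curve classes, that is, classes non-negative on pseudoeffective divisors \cite{BDPP}. Harder--Narasimhan and Jordan--H\"older filtrations exist, and $\mu_{\max}$ is additive on tensor products \cite{GKP}. By Ou's theorem \cite[Theorem 1.4]{Ou},
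\begin{equation}\label{eq:ou}
\mu_{\max}(\Omega)\leq0\quad\text{for every movable class.}
\end{equation}
Degrees of sheaves refer to $\gamma$ unless stated otherwise. No quasi-\'etale cover of $X$ has a non-zero reflexive form of positive degree \cite[Theorem 5.1]{GKKP}.

\step1 We describe the non-zero saturated subsheaves $\cH\subseteq\Omega$ of degree zero. If there are any, fix a Jordan--H\"older filtration of the maximal one. Each induced graded piece of $\cH$ has degree zero, so it vanishes or has full rank. In the latter case it agrees with the stable factor in codimension one, as no prime divisor has degree zero. So $\det\cH$ takes finitely many values, and every such $\cH$ is a subbundle wherever the fixed filtration consists of subbundles.

By \eqref{eq:ou}, ${-}\det\cH$ is pseudoeffective, hence numerically a non-negative multiple of $L$. It is not numerically trivial: otherwise it would be torsion, and its cyclic cover would carry a non-zero form. After replacing $L$ by a multiple, we may therefore assume that
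\begin{equation}\label{eq:det}
L\sim-b\det\cH\quad\text{for some }b=b(\cH)\in\Z_{>0}.
\end{equation}

\step2 Fix an ample Cartier divisor $A$. For $m\gg0$ put $\omega=A+mL$, and let $w$ be the width of $(X,\omega)$. From now on the constants in $\lesssim$ may depend on $X,L,A,\gamma$, but not on $m$. Note that $\omega\cdot\gamma=A\cdot\gamma$ is constant. We claim that
\begin{equation}\label{eq:w}
w\to\infty\quad\text{and}\quad w/m\to0\quad\text{as }m\to\infty.
\end{equation}
The first limit follows from $m\leq\omega^n\lesssim w^n$.

The width $w/m$ of $\alpha_m=L+A/m$ is non-increasing. Suppose that it stays above some $u>0$, and take fibrations for $\alpha_m$ at scale $u$. Along a subsequence they have the same $t$. The sets $\Bs_t(z)$ increase with $m$, so the fibre $V\neq X$ is eventually constant, and $\alpha_m^{\dim V}\cdot V\lesssim\alpha_m^n$. Let $F$ be the preimage of a very general hyperplane section of the base. Its components are covered by fibres and have bounded width. So Lemma \ref{lem:jets}(a)(c) gives $\alpha_m^{n-1}\cdot F\lesssim\alpha_m^n$. By restricting sections of $k\alpha_m$ to $k\varepsilon$ such preimages, we see that $\alpha_m-\varepsilon F$ is big for some $\varepsilon>0$ independent of $m$. Then $L-\varepsilon F$ is pseudoeffective, so $F\cdot\gamma=0$. This contradiction proves \eqref{eq:w}.

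\step3 We bound multiplicities of sections of vector bundles. Let $\mathcal E$ be a bundle with a filtration whose graded pieces are direct summands of sums of tensor powers $\Omega^{\otimes a}$, $a\geq0$. Let $D$ be a Cartier divisor with $k\omega-D$ nef, and let $y\in X$ be very general. We claim that
\begin{equation}\label{eq:ord}
\ord_ys\lesssim kw\quad\text{for all }0\neq s\in H^0\big(X_{\mathrm{reg}},\mathcal E(D)\big).
\end{equation}

Let $\pi$ be the blowup of $y$, with exceptional divisor $E$. As $\pi^*\omega-wE$ is on the boundary of the pseudoeffective cone, there is a movable class $\beta$ with $E\cdot\beta=1$ and $\pi^*\omega\cdot\beta=w$. The sheaf $\Omega$ embeds in a sum of copies of a fixed multiple of $A$, and $\pi^*A\cdot\beta\leq w$. So all subsheaves of $\pi^*\Omega$ have $\beta$-degree at most $Cw$, for a constant $C$.

Put $\beta'=\beta+Cw\,\pi^*\gamma$. Consider a saturated subsheaf of $\pi^*\Omega$, corresponding to $\cH\subseteq\Omega$. If $\deg\cH\leq-1$, its $\beta'$-degree is at most zero. If $\deg\cH=0$, then it equals $\pi^*\cH$ by Step 1, and its $\beta'$-degree is at most zero by \eqref{eq:ou}. Thus $\mu_{\max}(\pi^*\mathcal E)\leq0$ for $\beta'$. Hence $\ord_ys\leq\pi^*D\cdot\beta'\leq k(w+Cw\,A\cdot\gamma)$, as claimed.

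\step4 Let $p_1,p_2$ be the projections of $X\times X$. Put
$$Z=\pr(p_1^*L\oplus p_2^*L),\qquad\xi=m\zeta+p_1^*\omega+p_2^*\omega,$$
where $\zeta$ is the nef tautological class. Then $\xi$ is ample and $\xi^{2n+1}\geq m(\omega^n)^2$. The fibres $Z_y$ of $Z$ over the second factor are all isomorphic to the polarised variety $Z_1=\pr(L\oplus\OO_X)$.

The complement $Z^\circ$ of the two sections is the $\C^*$-torsor of isomorphisms $L_x\simeq L_y$. Its cotangent sheaf descends to an extension
$$0\to p_1^*\Omega\oplus p_2^*\Omega\to\cA\to\OO\to0.$$
The space $U=H^0(Z,k\xi)$ splits into eigenspaces $U_i$ with $0\leq i\leq km$. On $Z_y$, elements of $U_i$ give sections of $k\omega+iL$. In this step we show that for a constant $C$,
\begin{equation}\label{eq:wr}
r_Z(u)\lesssim\omega^n\,r_{Z_1}(u)\quad\text{whenever }u\geq Cw.
\end{equation}

Let $\Delta\simeq X_{\mathrm{reg}}$ be the identity section of $Z^\circ$ over the diagonal. Let $U'\subseteq U$ consist of the sections of order at least $2ku$ along $\Delta$, and let $\rho'$ be its codimension. Let $J$ be the bundle of jets of $k\xi$ on $Z$ of order less than $ku$, and let $\rho$ be the generic rank of $U\otimes\OO_Z\to J$.

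Suppose that $\rho>2\rho'$. Choose $\rho$ eigenvectors whose jets are independent at a very general point $z\in Z_y$. Their wedge is a non-zero section of $\bigwedge^\rho J|_{Z_y}$. Every element of $\bigwedge^\rho U$ is a sum of wedges with at least $\rho/2$ factors in $U'$. So this section has order at least $ku\rho/2$ at the point $\Delta\cap Z_y$. Being an eigenvector, it descends to a section on $X_{\mathrm{reg}}$ as in Step 3, with $D=\rho k\omega+iL$ and $i\leq\rho km$, and with the same order at $y$. Then \eqref{eq:ord} gives $u\lesssim w$. Hence $\rho\leq2\rho'$ for $u\geq Cw$.

To bound $\rho'$, filter $U$ by the order $a$ along $\Delta$. The $a$-th graded piece embeds into the sections of the saturated subsheaf $\mathcal J_a\subseteq\Sym^aN^*_\Delta\otimes k\xi|_\Delta$ which it generically generates. The fibre $Z_y$ is transversal to $\Delta$, and up to the $\C^*$-action the point $\Delta\cap Z_y$ is very general in $Z_1$. Restricting to $Z_y$ gives
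$$\textstyle\sum_{a<2ku}\rk\mathcal J_a\lesssim k^{n+1}r_{Z_1}(2u)\quad\text{for }k\gg0.$$
Now $N^*_\Delta$ is an extension of $\OO$ by $\Omega$, and $3\omega-\xi|_\Delta$ is nef. Let $\Gamma$ be a very general complete intersection curve of members of $|l\omega|$, with $l\gg0$ independent of $k$. By \eqref{eq:ou} and the Mehta--Ramanathan theorem, $\mu_{\max}(N_\Delta^*|_\Gamma)\leq0$. Filtering sections by their order along $\Gamma$ yields, for $k\gg0$,
$$h^0(\mathcal J_a)\leq\rk\mathcal J_a\cdot(3k/l+1)^{n-1}(3kl^{n-1}\omega^n+1)\lesssim\rk\mathcal J_a\cdot k^n\omega^n.$$
Summing over $a$ and using $r_{Z_1}(2u)\lesssim r_{Z_1}(u)$ proves \eqref{eq:wr}.

\step5 The fibrations of Lemma \ref{lem:jets}(b) on $Z$ are $\C^*$-equivariant. So their saturated conormal sheaves descend to subsheaves $\cN\subseteq\cA$. We restrict these to $X\times\{y\}$ for very general $y$, where $\mu_{\max}(\cA)\leq0$.

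We claim that \emph{for $m\gg0$ there is a fibration on $Z$ at a scale $u$ with $\lambda(Z)\lesssim u<\lambda(Z)$ and $\deg\cN=0$. The same holds on $(X,\omega)$, with $\cA=\Omega$.} The proofs are identical, so we treat $Z$. Write $N=\dim Z$ and $\lambda=\lambda(Z)$. Then $\lambda\to\infty$, as $\xi^N\lesssim\lambda^N$.

Let $\kappa$ be a large constant, on which the implied constants do not depend until it is fixed. Take fibrations at the scales $u_i=\lambda\kappa^{-(N+1)^i}$ for $0\leq i\leq N$, with fibres $V_i$. Two of them, with indices $i<j$, have the same codimension $c\geq1$. Put $u=u_j$, $V=V_j$ and $\eta=(u_i/\lambda)^N$. Lemma \ref{lem:jets}(a)(b) gives $\deg V\lesssim\deg V_i\lesssim\xi^N/u_i^c$. It also gives $u^{\codim_VW}\deg W\gtrsim\deg V$ for all $W\subseteq V$ through a very general point. Hence $r_V(u)\gtrsim\deg V$, and Lemma \ref{lem:jets}(c) bounds $\lambda(V)$. Thus
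\begin{equation}\label{eq:gap}
\lambda^c\deg V\lesssim\xi^N/\eta\quad\text{and}\quad\lambda(V)\lesssim u\leq\eta\lambda/\kappa.
\end{equation}

Let $d=-\deg\cN\in\Z_{\geq0}$, and let $\cN/\cN'$ be the last Harder--Narasimhan quotient of $\cN$. Then
$$\mu_{\max}(\cN')\leq0,\qquad\mu_{\max}(\cN/\cN')\leq-d/c,\qquad\mu_{\max}(\cA/\cN)\leq d.$$
At a general point $z$, filter $U$ by the order $a$ along the fibre through $z$, then by the order $b$ at $z$ of the leading term, and then by the degree $e$ of the resulting form in $\cN/\cN'$. This gives a filtration by saturated subsheaves of the descent $\bigoplus U_i\otimes\OO_X(-iL)$ of $U\otimes\OO_Z$, a sheaf of degree zero. Its graded pieces inject into
$$\Sym^{a-e}\cN'\otimes\Sym^e(\cN/\cN')\otimes\Sym^b(\cA/\cN)\otimes\OO_X(k\omega).$$
These maps are regular in codimension one: there the foliation by fibres is regular, and the maps are Taylor coefficients in adapted coordinates. Hence each piece has slope at most $-ed/c+bd+kA\cdot\gamma$.

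Let $\widetilde V$ be the fibre on a resolution of the fibration. Its normal bundle is trivial, so the leading terms lie in $\Sym^a\cN_z\otimes H^0(\widetilde V,k\xi)$. In particular $b\leq k\lambda(V)$, and clearly $a\leq k\lambda$. Counting monomials, the pieces with $e\leq\theta k\lambda$ have total rank at most
$$(\theta k\lambda+1)(k\lambda+1)^{c-1}h^0(\widetilde V,k\xi)\lesssim(\theta/\eta)\dim U$$
for $k\gg0$, by \eqref{eq:gap}. This is at most $\frac12\dim U$ if $\theta$ is a small constant times $\eta$. The degrees of all the pieces add up to zero, so
$$\theta\lambda d/2c\leq\lambda(V)d+A\cdot\gamma.$$
Fix $\kappa$ so large that $\lambda(V)\leq\theta\lambda/4c$, using \eqref{eq:gap}. Then $\lambda d\lesssim1$. As $d$ is an integer, $d=0$ for $m\gg0$.

\step6 We show that $\lambda(Z)/w\to\infty$. Take the fibration on $X$ from Step 5, with conormal sheaf $\cN$ and fibre $V$ of codimension $c$. Then $w^c\deg V\lesssim\omega^n$.

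A local volume form on the base gives a rational section $\vartheta$ of $\det\cN$. On a local index one cover, $\det\cN$ is generated by a reflexive $c$-form. This form extends to a resolution by \cite{GKKP}, so along a general fibre it is $\vartheta$ times a regular function. By \eqref{eq:det}, the power $\vartheta^{-b}$ therefore defines a non-zero regular section $\sigma$ of $L$ on $\widetilde V$.

Take two very general fibres $V,V'$ with such sections $\sigma,\sigma'$. After scaling, $[\sigma:\sigma']$ is a rational section of $Z$ over $V\times V'$ through a very general point of $Z$. On its resolved graph, $p_1^*L+p_2^*L-\zeta$ is effective. So the graph has degree $\lesssim(\deg V)^2$, and it has codimension $2c+1$. Lemma \ref{lem:jets} gives
$$mw^{2c}(\deg V)^2\lesssim\xi^{2n+1}\lesssim\lambda(Z)^{2c+1}(\deg V)^2.$$
Thus $(\lambda(Z)/w)^{2c+1}\gtrsim m/w$, which tends to infinity by \eqref{eq:w}.

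\step7 Now take the fibration on $Z$ from Step 5, with scale $u$, fibre $V$ and conormal sheaf $\cN\neq0$. By Step 6, $u/w\to\infty$. Let $W$ be the image of $V$ in the second factor, and let $V_y\subseteq Z_y$ be a component of a very general fibre of $V\to W$. Then $\deg V\geq\deg W\cdot\deg V_y$. By \eqref{eq:wr} and Lemma \ref{lem:jets},
$$\omega^nr_{Z_1}(u)\gtrsim u^{\codim V}\deg V\gtrsim u^{\codim W}\deg W\cdot r_{Z_1}(u)\gtrsim(u/w)^{\codim W}\omega^nr_{Z_1}(u).$$
So $W=X$ for $m\gg0$. By symmetry, $V$ dominates both factors. This means that $\cN\cap p_1^*\Omega=\cN\cap p_2^*\Omega=0$.

On $X\times\{y\}$ the bundle $\cA/p_1^*\Omega$ is trivial, and $\cN$ injects into it. A general projection embeds $\cN$ in a trivial bundle of the same rank. The determinant vanishes on a divisor of degree zero, so on no divisor. Thus $\cN$ is trivial in codimension one. But $\cN$ also injects into $\cA/p_2^*\Omega$, which is the Atiyah extension of $\OO$ by $\Omega$ defined by $L$. A non-zero section of this extension gives a non-zero $1$-form on $X_{\mathrm{reg}}$ or a holomorphic connection on $L|_{X_{\mathrm{reg}}}$. The first was excluded above. The second is impossible because $L\cdot A^{n-1}>0$. \qed

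\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\begin{lem}\label{lem:N}
The statement $(\mathrm N_n)$ holds for every $n$.
\end{lem}

\begin{proof}
For $n\leq3$ this is \cite[Theorem A]{LMPTX}. Assume $(\mathrm N_{n-1})$. Let $(X,B)$ be as in $(\mathrm N_n)$, and put $M=-(K_X+B)$. We may assume that the pair is $\Q$-factorial and terminal. Terminality \cite[Proposition 3.5]{dFH} and nefness pass to a very general fibre of a deformation, and num-effectivity passes back to the central fibre. So by Lemma \ref{lem:exists} we may assume that the pair is very general.

Suppose that some quasi-\'etale cover of $X$ is not rationally connected. By \cite[Theorem 1.1]{MW}, a further such cover has an MRC fibration which is locally constant with respect to the pair. Its fibre $(F,B_F)$ is rationally connected of dimension less than $n$, so $\kappa(F,-(K_F+B_F))\geq0$. In this situation \cite[Theorem F]{LMPTX} shows that $M$ is num-effective on the cover, hence on $X$.

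Otherwise Theorem \ref{thm:rat}(c) applies with $R$ a point. Suppose that $M$ is not num-effective. Write $[M]=(e_1+t_1[M])+(e_2+t_2[M])$ with $e_i\in\Eff(X)$ and $t_i\geq0$. Then $t_1+t_2\geq1$, which forces $e_1=e_2=0$. So $\R_{\geq0}[M]$ is a face of $\overline{\Eff}(X)^+$. By the proof of Theorem \ref{thm:rat}(c), Theorem \ref{thm:loo}(b) applies to this cone, so the face is cut out by a rational class $\gamma$. Now Theorem \ref{thm:eff} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Lemma \ref{lem:rational} we may assume that $B$ is a $\Q$-divisor. This changes neither the groups nor the marked variety in Definition \ref{dfn:vg}. Lemma \ref{lem:N} and Theorem \ref{thm:rat}(c) give $\overline{\Eff}(X)^+=\Eff(X)$. Together with Lemma \ref{lem:geo}, this yields
$$\Nef^e(X)=\Nef(X)^+\quad\text{and}\quad\Mov^e(X)=\overline{\Mov}(X)^+.$$
We conclude by Theorem \ref{thm:rat}(a)(b).
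\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Condition (C) holds in dimensions at most two by \cite{Tot}, and for abelian varieties by \cite{PS}.
\end{proof}

\section{Proofs of Theorems \ref{thm:C} and \ref{thm:D}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\mathcal E\subseteq\Sigma$ be the set of exceptional curves. We identify $N^1(X)_\R$ with $\mathcal E^\perp\subseteq N^1(S)_\R$. Write the pullback of $K_X+B$ as $K_S+B_S$. Then $B_S\geq0$ and ${-}(K_S+B_S)$ is nef. By adjunction, a negative curve not contained in $B_S$ is a $(-1)$-curve or a $(-2)$-curve, and it is a $(-2)$-curve if it lies in $\mathcal E$. In particular, self-intersections of curves on $S$ are bounded below.

If $K_S\equiv0$, then $X$ is canonical with $K_X\equiv0$, and we conclude by \cite{Tot} and Theorem \ref{thm:loo}. So assume that $K_S$ is not pseudoeffective. Let ${-}K_S=P+N$ be the Zariski decomposition. We will use the following observation.
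\begin{enumerate}
\item[$(*)$] If $\Pi$ is spanned by ${-}K_S$ and finitely many curves, then $\Pi\cap\Nef(S)$ is rational polyhedral.
\end{enumerate}
Indeed, nefness need only be tested on these curves and on the components of $N$. In particular, $\Nef^e(X)\subseteq\Nef(X)^+$.

\step1 Let $h$ be nef and big on $S$, and let $s>0$ be least such that $K_S+sh$ is pseudoeffective. For $s'$ slightly larger than $s$, the minimal model $\mu\colon S\to S'$ of $K_S+s'h$ does not depend on $s'$. The divisor $K_{S'}+s\mu_*h$ is semiample and not big. So
\begin{equation}\label{eq:surf}
sh\equiv-K_S+bF+E,
\end{equation}
with $E\geq0$ exceptional for $\mu$. Here either $F=0$ and $S'$ is a weak del Pezzo surface, or $b>0$ and $F$ is a general fibre of a ruling.

Let $C$ be a $(-2)$-curve with $h\cdot C=0$. Then $(K_S+s'h)\cdot C=0$. So $C$ is $\mu$-exceptional, or it misses the exceptional locus and satisfies $F\cdot C=0$.

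\step2 Assume that $S$ is rational and that $(S,\Sigma)$ is very general. Let $h\in\mathcal E^\perp$ be nef and big. Step 1 presents $S$ as an iterated blowup of a weak del Pezzo surface, or of a Hirzebruch surface $\mathbb F_e$ with fibre $F$. The number of blowups is bounded, and so is $e$, since self-intersections on $S$ are bounded below. These presentations therefore form a bounded family.

Thus $S$ has a very ample divisor $H$ such that $H^2$ and the degrees of ${-}K_S$, of $F$ and of the $\mu$-exceptional curves are bounded independently of $h$. The members of $\Sigma$ also have bounded degree. For components of $B_S$ this holds because ${-}K_S-B_S$ is nef. By Step 1, the others are $\mu$-exceptional curves, fibre components, or $(-2)$-curves on a weak del Pezzo surface.

Spread out any sequence of such triples $(S,\Sigma,H)$, so that the blowups take place in the family. Restricting to a curve through some $t_i$ gives a deformation of $(S,\Sigma)$. By Lemma \ref{lem:conj}, the classes $[H]$ form finitely many orbits under the group $G$ of isometries of $N^1(S)$ which preserve $K_S$, $\Nef(S)$ and each member of $\Sigma$. The same then holds for the classes of the curves in \eqref{eq:surf}. By $(*)$, the $G$-translates of one rational polyhedral subcone cover the relative interior of $\Nef(S)\cap\mathcal E^\perp$.

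\step3 Assume that $S$ is rational and that all its $(-2)$-curves lie in $\Sigma$. Pass to a very general $(S_t,\Sigma_t)$ by Lemma \ref{lem:exists}, and identify the Picard lattices. Nef classes remain nef. Conversely, every negative curve on $S$ deforms, as it is a $(-1)$-curve or lies in $\Sigma$. So a nef class on $S_t$ lies in the closed positive cone and is non-negative on the negative curves of $S$; hence it is nef on $S$. Therefore the conclusion of Step 2, which did not involve $X$, passes from $S_t$ to $S$.

In both rational cases, every nef integral divisor on $S$ has a section by Riemann--Roch, as ${-}K_S$ is pseudoeffective. Using Zariski decompositions, we get $\Nef^e(X)=\Nef(X)^+$ and $\Eff(X)=\overline{\Eff}(X)^+$. So $G$ acts on $\mathcal E^\perp$ through $\Cr(X)$, and Theorem \ref{thm:loo} applies.

\step4 Finally, assume that $S$ is ruled over a curve $T$ of genus $g\geq1$. The ruling is unique, so by \eqref{eq:surf} the cone $\Nef(S)$ lies in the cone spanned by ${-}K_S$ and the fibre components. By $(*)$, the cones $\Nef(S)$ and $\Nef(X)$ are rational polyhedral. It remains to see that $P$ is num-effective, since then $\Nef^e(X)=\Nef(X)$.

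This is clear unless $P^2=0$ and $2a:=P\cdot F>0$. In that case $K_S\cdot P=0$. The $(-1)$-curves in a reducible fibre have total multiplicity at least two. So we can contract $S$ to a $\pr^1$-bundle $S_1$ over $T$, choosing at each step a $(-1)$-curve of $P$-degree $m_i\leq a$. Write $P\equiv-aK_{S_1/T}+bF-\sum m_iE_i$, where the $E_i$ are total transforms. Then $P^2=0$ gives $4ab=\sum m_i^2$, and so
$$0=K_S\cdot P=2a(2g-2)+\sum m_i(1-m_i/2a).$$
Hence $g=1$ and $m_i=b=0$. Thus $P$ is the pullback of the nef divisor $-aK_{S_1}$, which is num-effective by $(\mathrm N_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $Y$ be an abelian surface of Picard number two whose intersection form does not represent zero, and let $L$ be a line bundle with $L^2<0$. Let $X=\pr(\OO_Y\oplus L)$, with tautological class $\zeta$, and let $B$ be the sum of the two disjoint sections. Then $K_X+B\sim0$. A very general fibre of a deformation of $(X,B)$ is of the same form. By Lemma \ref{lem:exists} we may therefore assume that $(X,B)$ is very general.

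Choose real coordinates $(x,y)$ on $N^1(Y)_\R$ such that $\Nef(Y)=\overline{\Eff}(Y)$ is the positive quadrant and $L=(1,-1)$. Both axes are irrational. For $D=(x,y)$, the class $D+a\zeta$ restricts to $D$ and $D+aL$ on the two sections. Hence
$$\Nef(X)=\overline{\Mov}(X)=\{x\geq0,\ y'\geq0,\ a\geq0\},\quad\text{where }y'=y-a.$$
The cubic form is a positive multiple of
$$6\int_0^a(x+t)(y-t)\,dt=6axy'+3a^2(x+y')+a^3.$$
The extremal ray $x=y'=0$ is irrational and big. So $\Nef^e(X)$ is not a union of rational polyhedral cones, which excludes groups preserving the lattice. A group preserving the cone and the cubic form is finite, so a polyhedral fundamental domain would make $\Nef^e(X)$ closed. But the ray $y=a=0$ is not effective, as it is the pullback of an irrational extremal ray of $\overline{\Eff}(Y)$.
\end{proof}

\end{document}
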